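\documentclass{article}
\usepackage{amssymb,amsthm,mathrsfs,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Eis}{\mathrm{Eis}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{theoremA}{Theorem A}
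\newtheorem*{theoremB}{Theorem B}

\title{Central zeros and Selmer groups for $\GL_n$\\ without ordinarity or self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be the unitary twist of a regular algebraic cuspidal automorphic representation of $\GL_n$ over a CM field containing an imaginary quadratic field, and suppose that $s=\frac12$ and $s=\frac32$ are critical for $\Pi$. We show that if $L(\Pi,\frac12)=0$, then the $p$-adic Selmer group of $\Pi$ is non-zero for all but finitely many $p$, as predicted by Bloch and Kato. No hypothesis is made on self-duality, slopes or Galois image. When the Galois representations of $\Pi$ are irreducible, we deduce that infinitely many finite order twists of $\Pi$ have non-zero central value.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $V$ be the $p$-adic Galois representation of a regular algebraic cuspidal automorphic representation (RACAR) of $\GL_n$. According to Bloch and Kato \cite{BK}, a critical value of $L(V,s)$ should vanish exactly when the corresponding Selmer group is non-zero. Proving statements of this kind is a principal aim of the theory of $p$-adic $L$-functions. For RACARs of $\GL_3$ of general type, such functions were constructed by Loeffler--Williams \cite{LW} at nearly ordinary primes, and by Dimitrakopoulou--Rockwood \cite{DR} at primes admitting a refinement of small slope. Selmer classes have been produced from central zeros by Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU06,SU14}. These arguments apply to representations which are self-dual or conjugate self-dual up to twist, and they move a refinement at $p$ in a $p$-adic family.

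Here we produce Selmer classes from central zeros for representations of general type, in every rank, without choosing a refinement. Let $F$ be totally real or CM, let $n\geq2$, and let $\Pi$ be a unitary cuspidal representation of $\GL_n(\A_F)$. We impose the following condition.
\begin{itemize}
\item[$(*)$] For each $\tau:F\to\C$, the parameter of $\Pi$ at $\tau$ restricts on $\C^\times$ to $\bigoplus_{i=1}^n(z/\bar z)^{a_{\tau,i}}$, where $a_{\tau,1},\dots,a_{\tau,n}$ are distinct elements of $\frac12+\Z$ with $|a_{\tau,i}|\geq\frac32$.
\end{itemize}
This says that $\Pi|\cdot|^{n/2}$ is a RACAR and that $s=\frac12$ and $s=\frac32$ are critical for $\Pi$. For $n=2$ and $F=\Q$ it describes the newforms of even weight at least $4$. Let $V$ be the Galois representation with $L(V,s)=L(\Pi,s+\frac12)$, and let $\Sel(F,V)\subset H^1(F,V)$ be the group of classes which satisfy the Bloch--Kato condition at every place above $p$. Our main result is the following (see Theorem \ref{thm:main} and Lemma \ref{lem:good}).

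\begin{theoremA}
Let $F$ be a CM field containing an imaginary quadratic field, and let $\Pi$ satisfy $(*)$. If $L(\Pi,\frac12)=0$, then $\Sel(F,V)\neq0$ for all but finitely many primes $p$.
\end{theoremA}

\begin{remark}
The group $\Sel(F,V)$ equals $H^1_f(F,V)$ provided that $H^0(F_v,V^\vee(1))=0$ for all finite $v\nmid p$. This vanishing is known wherever the parameter of $\Pi_v$ has trivial monodromy operator. At the remaining places it would follow from full local-global compatibility. We do not prove the converse of Theorem A, and $(*)$ excludes elliptic curves.
\end{remark}

The theorem applies, for instance, to a RACAR of $\GL_3(\A_\Q)$ after base change and twist by a Hecke character, including at primes where every refinement has critical slope. It also has a purely analytic consequence (see Theorem \ref{thm:nonvan}).

\begin{theoremB}
Let $F$ be totally real or CM, and let $\Pi$ satisfy $(*)$. Suppose that $\Pi$ is supercuspidal at some finite place, or more generally that $V$ is irreducible for infinitely many $p$. Then $L(\Pi\times\eta,\frac12)\neq0$ for infinitely many finite order Hecke characters $\eta$ of $F$.
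\end{theoremB}

Over $\Q$, analytic methods give non-vanishing Dirichlet twists for $n=2$ \cite{Roh}, $n=3$ \cite{Luo} and $n=4$ \cite{RY}. In higher rank, Dimitrov--Januszewski--Raghuram \cite{DJR} use $p$-adic $L$-functions to treat ordinary representations with a Shalika model. For totally real $F$, our proof of Theorem B uses the computation of complex conjugation in \cite{CLH}, which depends on Arthur's classification. Theorem A and the CM case of Theorem B do not use it.

\subsection{Outline of the construction}

As in the work of Ribet \cite{Rib} and Wiles \cite{Wil}, the Selmer class comes from a congruence between an Eisenstein series and cusp forms. Following Harder \cite{Har} and Berger \cite{Ber}, we look for the congruence in Betti cohomology. The $L$-value enters, as in \cite{HR}, through the constant term of an Eisenstein class for $\GL_{n+1}$. The usual way to force a congruence is to exhibit a denominator in an Eisenstein class. We use torsion instead. By the vanishing theorem of Caraiani--Scholze \cite{CS} and Koshikawa \cite{Kos}, a generic torsion class in the middle cohomology of the Borel--Serre boundary for $U(N,N)$ lifts to a cuspidal class.

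We induce to $U(N,N)$ from three blocks: a twist $\rho$ of $\Pi$, a character $\chi$, and an auxiliary representation $\xi$ whose purpose is to lower the cohomological degree. Each ordering of the blocks contributes to a corner of the boundary, and Eisenstein classes on the edges join these contributions. When $L(\Pi,\frac12)=0$, one of the edge classes has a free end, and three edges form a Mayer--Vietoris cocycle (Proposition \ref{prop:cocycle}).

Next we raise the level at a prime $\ell$ where the Euler factor relating $\rho$ and $\xi$ is $p$-adically very small. A stabilisation of the cocycle is divisible by this factor, and the quotient gives a torsion class of large order. This produces congruences with cusp forms modulo arbitrarily high powers of $p$ (Theorem \ref{thm:cong}). The cusp forms have fixed weight and level prime to $p$, which is why slopes play no role.

In the limit we obtain a non-split crystalline extension of $\chi$ by another constituent. A twisting argument (Proposition \ref{prop:twist}) lets us arrange in advance that only $\rho$ can supply this constituent. The same twisting argument deduces Theorem B from Theorem A.

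\subsection{Structure of the paper}

Section \ref{sec:groups} proves the local identity behind the divisibility. Section \ref{sec:auto} recalls the Galois representations we need, and Section \ref{sec:selmer} treats Selmer groups of twists. Section \ref{sec:lss} describes the cohomology of the boundary. We build the cocycle in Section \ref{sec:eis} and the congruence in Section \ref{sec:cong}. Sections \ref{sec:class} and \ref{sec:nonvan} prove the two theorems.

\subsection*{Notation}
We fix an isomorphism $\bar\Q_p\cong\C$. The ring $\cO$, with uniformiser $\varpi$, is the ring of integers of a sufficiently large finite extension $E/\Q_p$. Frobenius elements are geometric and correspond to uniformisers. The cyclotomic character $\varepsilon$ corresponds to $|\cdot|$ and has Hodge--Tate weight $1$. For a CM field $F$ we write $c$ for complex conjugation, $F^+$ for its fixed field, and $\pi^*=(\pi^c)^\vee$.

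\section{Algebraic groups and representations}\label{sec:groups}

\subsection{Algebraic groups}

Let $G$ be the quasi-split unitary group $U(N,N)$ for $F/F^+$, viewed over $\Q$. Put $e=[F^+:\Q]$ and $d=eN^2$. A subset $J=\{j_1<\dots<j_a\}$ of $\{1,\dots,N\}$ determines a standard parabolic $P_J$, with Levi subgroup
\[
M_J=\GL_{j_1/F}\times\GL_{j_2-j_1/F}\times\dots\times\GL_{j_a-j_{a-1}/F}\times U(N-j_a,N-j_a).
\]
A place $\lambda$ of $F$ split over $F^+$ identifies a local component of $G$ with $\GL_{2N}(F_\lambda)$. There $P_J$ becomes block upper triangular, with blocks ending at the indices $j$ and $2N-j$ for $j\in J$.

\subsection{An identity in induced representations}

Let $\ell\neq p$ be a prime with $\ell^{1/2}\in\cO$. Let $K_0\subset\GL_m(\Z_\ell)$ be the stabiliser of the first coordinate line modulo $\ell$, and set
\[
U=\ell^{(1-m)/2}\,[K_0\,\mathrm{diag}(\ell,1,\dots,1)\,K_0].
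\]
For a function $f$ on $\GL_m(\Q_\ell)$ and $1\leq a\leq m$, let $f^{[a]}$ be the function which vanishes on $P_{(a,m-a)}(\Q_\ell)K_0$ and agrees with $f$ elsewhere. Thus $f^{[m]}=0$. We put $f^{[0]}=f$. For a polynomial $Q=\prod(X-\alpha_i)$ we write $Q^\sharp=\prod(X-\alpha_i/\ell)$.

The following is an integral form of a special case of Casselman's formula \cite{Cas}.

\begin{lemma}\label{lem:local}
Let $P\subset\GL_m$ be a standard parabolic with Levi $M$, and let $H$ be a smooth $\cO[M(\Q_\ell)]$-module. Let $f$ be a spherical vector in the normalised induction $\Ind_P^{\GL_m}H$. Suppose that $f(1)$ is an eigenvector for the spherical Hecke algebra of $M$, with Satake parameters $\alpha_1,\dots,\alpha_m$ listed block by block. Let $a<b$ each be $0$ or the last index of a block, and put $Q=\prod_{a<i\leq b}(X-\alpha_i)$. Then
\[
Q(U)f^{[a]}=Q^\sharp(U)f^{[b]}.
\]
\end{lemma}

\begin{proof}
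It suffices to treat the universal module $H=C_c(M(\Q_\ell)/M(\Z_\ell),\cO)$, with the coefficients of $Q$ read as Hecke operators. The maps from this module to the complex unramified principal series of $M$ are jointly injective. We may therefore assume that $P$ is the Borel subgroup, $H$ is a character, $f(1)=1$ and, by induction, $b=a+1$.

A $K_0$-invariant vector $\phi$ is determined by its values $\phi_j$ at permutation matrices taking the first basis vector to the $j$th. The cosets defining $(U\phi)_j$ correspond to the hyperplanes in $\F_\ell^m$ not containing the $j$th basis vector. Sort these by the first index $i\leq j$ at which their equation has a non-zero coefficient. There are $\ell^{m-j}$ with $i=j$, and $(1-\ell^{-1})\ell^{m-i}$ for each $i<j$. Each contributes $\ell^{i-(m+1)/2}\alpha_i\phi_i$. Hence
\[
(U\phi)_j=\alpha_j\phi_j+(1-\ell^{-1})\sum_{i<j}\alpha_i\phi_i.
\]
Since $f^{[a]}$ is the indicator function of $\{j>a\}$, this gives $(U-\alpha_{a+1})f^{[a]}=(U-\alpha_{a+1}/\ell)f^{[a+1]}$.
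\end{proof}

\section{Automorphic representations}\label{sec:auto}

\subsection{Galois representations for $\GL_n$}

Let $F$ be totally real or CM. Let $\pi$ be a cuspidal representation of $\GL_n(\A_F)$ whose parameter at each $\tau$ is $\bigoplus_i z^{w_{\tau,i}}\bar z^{w'_{\tau,i}}$, with $w_{\tau,1},\dots,w_{\tau,n}$ distinct integers. There is a semisimple representation $r(\pi)$ of $G_F$ over $\bar\Q_p$ with the following properties.
\begin{itemize}
\item At each finite $v\nmid p$ it agrees with the parameter of $\pi_v$ up to semisimplification, and it is unramified if $\pi_v$ is \cite{HLTT,Sch,Var}.
\item It is de Rham, with $\tau$-Hodge--Tate weights $w_{\tau,i}$ \cite[\S1.2]{AHTW}. (The totally real case follows by base change.)
\end{itemize}
For $\Pi$ satisfying $(*)$ we set $V=r(\Pi|\cdot|^{1/2})$.

By genericity and \cite{JS}, the Satake parameters at $v$ of a unitary cuspidal representation satisfy
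\begin{equation}\label{eq:JS}
q_v^{-1/2}<|\alpha_i|<q_v^{1/2}.
\end{equation}
In particular, no two of them have ratio $q_v$.

\begin{definition}
A prime $p>2(n+1)^2$ is \emph{good} for $\Pi$ if $F$ and $\Pi$ are unramified at $p$ and there is an odd prime $r\neq p$ with the following properties. It splits completely in $F$, and $\Pi$ is unramified above it. For each $v\mid r$, the eigenvalues $\bar\alpha_i$ of $\Frob_v$ on $V$ modulo $\varpi$ satisfy
\[
\bar\alpha_i\neq r\bar\alpha_j\quad(i\neq j),\qquad \bar\alpha_i\notin\{1,r,r^{-1}\}.
\]
\end{definition}

\begin{lemma}\label{lem:good}
All but finitely many $p$ are good, for every choice of $\bar\Q_p\cong\C$.
\end{lemma}
\begin{proof}
Fix any odd prime $r$ which splits completely in $F$ and above which $\Pi$ is unramified. The eigenvalues of $\Frob_v$ are algebraic numbers independent of $p$, and by \eqref{eq:JS} they satisfy the required inequalities in $\C$.
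\end{proof}

\subsection{Unitary groups}

Suppose that $F$ contains an imaginary quadratic field $F_0$. Let $\pi$ be a discrete automorphic representation of $U(m,m)$ having the infinitesimal character of an algebraic representation. It is cohomological by \cite{SR}. By Shin's theorem \cite{Shin}, it has a base change $\BC(\pi)$ to $\GL_{2m}(\A_F)$, which is an isobaric sum of conjugate self-dual discrete representations. This is compatible with infinitesimal characters, and with local base change at primes which split in $F_0$ or at which $F$ and $\pi$ are unramified. For the passage from similitude groups, see \cite[Theorem 2.3.3]{ACC}.

We call a system of Hecke eigenvalues for $G$, in any characteristic, \emph{generic} if for every $v\mid r$ no two of its $2N$ Satake parameters have ratio $r$. We apply the same term to representations of Levi subgroups, through parabolic induction.

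\begin{lemma}\label{lem:nores}
Let $\pi$ be a twist of a discrete automorphic representation of $M_J$. Suppose that $\pi$ is generic, and that its induction to $G$ has the infinitesimal character of an algebraic representation. Then $\pi$ is cuspidal, and the base change of its unitary factor is a sum of unitary cuspidal representations.
\end{lemma}
\begin{proof}
By \cite{MW}, a non-cuspidal discrete representation of a general linear group has two Satake parameters at $v$ with ratio $r$. This deals with the general linear factors, and with the base change of the unitary factor $\pi_0$. If $\pi_0$ were not cuspidal, its cuspidal support would include a non-unitary representation of a general linear group. The Satake parameters of $\BC(\pi_0)$ would then be those of an isobaric sum with a non-unitary cuspidal term. This contradicts the uniqueness of isobaric decompositions \cite{JS}.
\end{proof}

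For generic cuspidal cohomological $\pi$ on $G$, we can thus form $r(\BC(\pi)|\cdot|^{-1/2})$ summand by summand. It is crystalline if $F$ and $\pi$ are unramified at $p$ \cite[Theorem 2.1.1]{BLGGT}.

\section{Selmer groups}\label{sec:selmer}

In this section $F$ is any number field and $p$ is odd. Galois representations are de Rham and unramified almost everywhere.

\subsection{Euler characteristics}

For such a representation $A$, let $\delta(A)$ be the number of positive Hodge--Tate weights of $A$, counted over all $\tau$, minus $\sum_{v\mid\infty}\dim H^0(F_v,A)$. If neither $A$ nor $A^\vee(1)$ has invariants, Poitou--Tate duality gives
\begin{equation}\label{eq:PT}
\dim H^1_f(F,A)-\dim H^1_f(F,A^\vee(1))=\delta(A).
\end{equation}
For finite $v\nmid p$, the quotient $H^1(F_v,A)/H^1_f(F_v,A)$ has the dimension of $H^0(F_v,A^\vee(1))$. Hence $\Sel(F,A)=H^1_f(F,A)$ if, at every such $v$, some Frobenius lift does not have the eigenvalue $q_v^{-1}$ on $A$.

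\subsection{Twisting}

Mazur and Rubin \cite{MR} reduce Selmer ranks by twisting, under hypotheses on the residual image. The next result needs no such hypothesis. Its proof patches tame cyclic extensions in the manner of Taylor and Wiles, and uses Chebotarev's theorem to make a tame height pairing non-zero.

\begin{proposition}\label{prop:twist}
Let $A_1,\dots,A_h$ be absolutely irreducible with $\delta(A_i)\leq0$, and let $\Sigma$ be a finite set of places. There is a character $\eta\neq1$ of $G_F$ of odd order, trivial on the decomposition groups at $\Sigma$, such that $H^1_f(F,A_i\otimes\eta)=0$ for all $i$.
\end{proposition}

\begin{proof}
Enlarge $\Sigma$ to contain the places above $p\infty$ and those where some $A_i$ ramifies. Choose a character $\eta_0$ of odd prime order $p'\neq p$, trivial at $\Sigma$ and ramified at some other place. Choose $g_0$ in the inertia group at that place, generating a pro-$p'$ group, with $\zeta=\eta_0(g_0)\neq1$.

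Consider the characters $\eta=\eta_0\eta'$, where $\eta'$ has $p$-power order and is trivial at $\Sigma$. Pick one which minimises $\sum_i\dim H^1_f(F,A_i\otimes\eta)$, and replace each $A_i$ by its twist. Then $g_0$ acts on every $A_i$ by the scalar $\zeta\not\equiv1\bmod\varpi$, and $\varepsilon(g_0)=1$. Suppose for a contradiction that $H^1_f(F,A)\neq0$ for $A=A_1$. Let $S\supset\Sigma$ be a finite set containing all ramified places, such that $\cO_{F,S}$ has trivial class group.

\emph{Step 1: an element of $G_{F,S}$.} By \eqref{eq:PT}, we also have $H^1_f(F,A^\vee(1))\neq0$. Take cocycles $u,u'$ representing non-zero classes in the two groups, with values in dual lattices $T$ and $T^\vee(1)$. We may assume that $u(g_0)=u'(g_0)=0$. The class of $u\cup u'$ in $H^2(G_{F,S},\cO(1))$ has trivial local invariants, so $u\cup u'=db$ for a continuous cochain $b$. On the pro-$p'$ group generated by $g_0$ this cochain is a homomorphism, so $b(g_0)=0$.

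Let $H$ be the common kernel of $\varepsilon$ and the $A_i$. The element $g_0$ is central in $G_{F,S}/H$, and acts on $A$ and $A^\vee(1)$ by the distinct non-trivial scalars $\zeta$ and $\zeta^{-1}$. Hence $u|_H$ and $u'|_H$ are non-zero homomorphisms, and $A\not\cong A^\vee(1)$. It follows that $(u,u')(H)$ spans $A\oplus A^\vee(1)$. For $h_1,h_2\in H$ we have
\[
b([h_1,h_2])=\pm\big(\langle u(h_1),u'(h_2)\rangle-\langle u(h_2),u'(h_1)\rangle\big),
\]
and we can choose $h_1,h_2$ to make this non-zero. Put $g=g_0[h_1,h_2]$. Then $u(g)=u'(g)=0$ and $b(g)\neq0$. Moreover $g$ acts by $\zeta$ on each $A_i$, and it fixes all $p$-power roots of $S$-units.

For $M\geq1$ choose a prime $\fl_M\notin S$ whose Frobenius agrees with $g$ in a large finite quotient of $G_{F,S}$. We take this quotient to see the $A_i$, $u$, $u'$ and $b$ modulo $p^M$, and the $p^M$th roots of $S$-units. By class field theory there is a surjection $\varphi_M:G_{F,S\cup\fl_M}\to\Gamma_M=\Z/p^M$ which is trivial at $S$ and totally ramified at $\fl_M$.

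\emph{Step 2: patching.} Write $\cO[\Gamma_M]$ as a quotient of $\Lambda=\cO[[Y]]$, with $1+Y$ mapping to the generator. For $v\in S$ let $\mathcal L_v\subset H^1(F_v,A/T)$ be the image of $H^1_f(F_v,A)$. Let $X_M$ be the Pontryagin dual of the subgroup of
\[
H^1(G_{F,S\cup\fl_M},(A/T)\otimes\cO[\Gamma_M])
\]
defined by the local conditions $\mathcal L_v\otimes\cO[\Gamma_M]$. Because of the scalar $\zeta$, no subquotient of the coefficient module has invariants, or cohomology at $\fl_M$. Hence $X_M/YX_M$ is independent of $M$, of rank $\dim H^1_f(F,A)$. Likewise, the specialisations of $X_M$ at characters of $\Gamma_M$ compute $H^1_f$ of the corresponding twists of $A$. In particular the $X_M$ have boundedly many generators. Along a subsequence, they converge modulo each power of the maximal ideal to a finitely generated $\Lambda$-module $X$. We do this for all $A_i$ at once.

We claim that $\mathrm{rank}_\Lambda X=\mathrm{rank}_\cO X/YX$. For each $A_i$ the inequality $\leq$ holds. Choose a $p$-power root of unity at which all the limit modules have their generic rank. For large $M$, the specialisation of $X_M$ there has at most this rank. A strict inequality would therefore contradict the minimality of $\eta$.

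So $X$ is free after localising at $(Y)$, and $Y:X/YX\to X/Y^2X$ has finite kernel. The kernel of its reduction modulo $p^j$ is then killed by some $p^a$ independent of $j$. Fix $j$ and take $M$ large. Dualising, we find that $p^au$ lifts to a cocycle $p^au+Yx$ with values in $(T/p^j)[Y]/(Y^2)$, twisted by $1+Y\varphi_M$, which satisfies the local conditions.

\emph{Step 3: reciprocity.} We have $dx=-p^a\varphi_M\cup u$. Hence $x\cup u'-p^a\varphi_M\cup b$ is a $2$-cocycle with values in $(\cO/p^j)(1)$. Its invariant at $v\in S$ is zero, since $\varphi_M$ vanishes there and $x$ maps into $\mathcal L_v$. On the decomposition group at $\fl_M$, the cocycle $u'$ vanishes modulo $p^j$, and $b$ is the unramified homomorphism taking Frobenius to $b(g)$. The invariant there is thus a unit times $p^ab(g)$. The invariants sum to zero, so $p^ab(g)\equiv0\bmod p^j$ for all $j$. This is a contradiction.
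\end{proof}

\section{Locally symmetric spaces and cohomology}\label{sec:lss}

From here until Section \ref{sec:nonvan}, $F$ is a CM field containing an imaginary quadratic field.

\subsection{The Borel--Serre boundary}

Let $K\subset G(\A_f)$ be a neat level, hyperspecial at $p$, at $r$, and outside a finite set $S$ of primes. We assume that $S$ contains $p$ and the primes ramified in $F$, and that $r\notin S$. Let $Y$ be the Borel--Serre compactification of the locally symmetric space of level $K$; it has dimension $2d$. Write $Y_J$ for the closure of the stratum of $P_J$. Then
\[
Y_\emptyset=Y,\qquad \partial Y=\bigcup_jY_j,\qquad Y_J=\bigcap_{j\in J}Y_j.
\]
Cohomology is taken with coefficients in a $G(\Z_p)$-stable lattice in an irreducible algebraic representation $\mathscr V$, and we display only the ring of scalars. Let $\T^S$ be the spherical Hecke algebra over $\cO$ away from $S$.

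\begin{theorem}[Caraiani--Scholze, Koshikawa]\label{thm:CS}
If $\fm\subset\T^S$ is a generic maximal ideal, then $H^d(Y,\cO)_\fm$ is torsion-free and surjects onto $H^d(\partial Y,\cO)_\fm$.
\end{theorem}
\begin{proof}
By \cite[Theorem 1.3]{Kos}, which extends \cite{CS}, the mod $p$ cohomology at $\fm$ vanishes below degree $d$, and its compactly supported version vanishes above degree $d$. The Hochschild--Serre spectral sequence extends this to our coefficients. The long exact sequences then give the claim, as in \cite[Theorem 4.3.3]{ACC}.
\end{proof}

\subsection{Automorphic cohomology classes}

A \emph{cuspidal datum} is a pair $\fs=(P_I,\pi)$, where $\pi$ is a cuspidal representation of $M_I(\A)$, not necessarily unitary. We consider only generic data with the infinitesimal character of $\mathscr V^\vee$. Let $\C[\mathfrak a_I]$ be the space of polynomials in the logarithmic height function of $P_I$, and set
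\[
H(\fs)=H^\bullet\big(\mathfrak g,K_\infty;\Ind_{P_I}^G(\pi\otimes\C[\mathfrak a_I])\otimes\mathscr V\big)^K.
\]
By \cite[III.3.3]{BW}, the archimedean part is the cohomology of $\pi_\infty$ modulo the split centre, shifted by the length of a Kostant representative. The same computation shows that the cohomology of $\Ind_{P_I}^G\pi$ surjects onto $H(\fs)$.

\begin{proposition}\label{prop:franke}
The generic part of $H^\bullet(Y_J,\C)$ is a direct sum of spaces $H_J[\fs]$, indexed by the $M_J$-association classes of data with $I\supset J$. Restriction to deeper strata respects these classes, and so gives a map $\CT_{\fs'}:H_J[\fs]\to H(\fs')$ for each $\fs'$ in the class of $\fs$. Suppose that the real exponent of $\fs$ is dominant for $M_J$. Then:
\begin{enumerate}
\item The map $\CT_\fs$ is an isomorphism.
\item If the intertwining operators $M(w)$ for $M_J$ are holomorphic at $\fs$, then $\CT_{w\fs}\circ\CT_\fs^{-1}$ is induced by $M(w):\Ind\,\pi\to\Ind\,w\pi$.
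\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Theorem 18]{Fra} for $M_J$, the cohomology of $Y_J$ is computed by automorphic forms on $M_J(\Q)N_J(\A)\backslash G(\A)$, where $N_J$ is the unipotent radical of $P_J$. Restriction corresponds to taking constant terms. The decomposition is the one by cuspidal support \cite[Theorem 1.4]{FS}.

By \cite[Theorem 14]{Fra}, each summand has a filtration whose graded pieces are induced from dominant twists of discrete representations with the given cuspidal support, tensored with polynomials. By Lemma \ref{lem:nores}, only the cuspidal datum occurs. Its stabiliser in the Weyl group is trivial, because the infinitesimal character is regular. Franke's Eisenstein map is therefore an isomorphism from $\Ind(\pi\otimes\C[\mathfrak a_I])$ onto the summand, and its inverse is the $\fs$-component of the constant term. This proves (1).

Every class in $H(\fs)$ comes from $\Ind\,\pi$. Under the hypothesis of (2), it is therefore represented by values of Eisenstein series, and (2) is the formula for their constant terms.
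\end{proof}

Taking $J=\emptyset$, we see that a generic class in $H^\bullet(Y,\C)$ is cuspidal if it vanishes on every $Y_j$.

\section{Eisenstein series and Eisenstein classes}\label{sec:eis}

Fix $\Pi$ satisfying $(*)$ and a good prime $p$, with auxiliary prime $r$. Put
\[
k=n(n+1),\qquad N=n+1+k=(n+1)^2.
\]

\subsection{The inducing data}

Choose $t\in\frac12+\Z$ with $t>1+\max|a_{\tau,i}|$. We take $t$ so large that, at every finite $v\nmid p$, the eigenvalues of a Frobenius lift on $V^{c,\vee}(-2t)$ have absolute value greater than $1$. By \eqref{eq:JS}, this is a condition at finitely many places. Choose an integer $y>4t+5$.

By the Grunwald--Wang theorem, there is a cyclic CM field $L$ of degree $k$ in which $p$ and $r$ split completely, and which is totally ramified at some prime where $F$ and $\Pi$ are unramified. Let $F'=FL$. Label the embeddings of $L$ by $j\in\{\pm1,\dots,\pm k/2\}$, so that conjugation changes the sign. Let $\nu$ be a unitary Hecke character of $F'$ of type $(z/\bar z)^{yj}$ at all embeddings extending the $j$th one. Its automorphic induction $\Xi$ to $\GL_k(\A_F)$ is cuspidal \cite{AC}. Let $\psi$ be a finite order Hecke character of $F$. We take $\nu$ and $\psi$ unramified above $pr$, and set
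\[
\chi=\psi|\cdot|^t,\qquad \rho=\Pi|\cdot|^{1/2}\otimes\chi,\qquad \xi=\Xi|\cdot|^{-t-2}.
\]
Words denote cuspidal data. For example, $\rho\chi\xi$ is a datum on $P_{\{n,n+1,N\}}$. Its infinitesimal character at $\tau$ consists of the distinct half-integers
\[
a_{\tau,i}\pm(t+\tfrac12),\qquad \pm t,\qquad yj\pm(t+2),
\]
and this determines $\mathscr V$.

For each block $\pi$ write $V_\pi=r(\pi\otimes\chi^{-1})$. Thus $V_\rho=V$ and $V_\chi=\mathbf 1$, while $V_{\chi^*}=(\psi\psi^c)^{-1}\varepsilon^{-2t}$ and $V_{\rho^*}=V^{c,\vee}\otimes V_{\chi^*}$. Put
\[
\sigma=V\oplus\mathbf 1\oplus V_\xi\oplus V_{\xi^*}\oplus V_{\chi^*}\oplus V_{\rho^*}.
\]

\begin{lemma}\label{lem:data}
We can choose $\psi$ and $\nu$ so that:
\begin{enumerate}
\item the eigensystem of $\rho\chi\xi$ is generic modulo $\varpi$, and for $v\mid r$ the eigenvalue $1$ of $\sigma(\Frob_v)$ is simple modulo $\varpi$;
\item $\Sel(F,V_\pi)=0$ for $\pi\in\{\xi,\xi^*,\chi^*,\rho^*\}$.
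\end{enumerate}
\end{lemma}

\begin{proof}
Since $p$ is good, (1) holds within $V\oplus\mathbf 1$ and within its conjugate dual. Twisting $\psi$ and $\nu$ multiplies their values at the places above $r$ by arbitrary roots of unity. This lets us secure the remaining inequalities. All further twists will be trivial above $pr$.

In (2) no Frobenius eigenvalue has absolute value $q_v^{-1}$, so $\Sel=H^1_f$. The constituents of $\Ind_F^\Q(V_{\rho^*}\oplus V_{\chi^*})$ have only negative Hodge--Tate weights, so they have $\delta\leq0$. Apply Proposition \ref{prop:twist} to them over $\Q$. The resulting character has odd order, so it equals $\eta^{-2}$ for one of its own powers $\eta$. Replacing $\psi$ by $\psi\cdot(\eta\circ\mathrm N_{F/\Q})$ settles $\rho^*$ and $\chi^*$.

The representations $V_\xi$ and $V_{\xi^*}^{c,\vee}(1)$ are irreducible. Half of their Hodge--Tate weights are positive, so they have $\delta=0$. Twisting $\Xi$ by a character of $G_F$ twists both by that character. Proposition \ref{prop:twist} over $F$, together with \eqref{eq:PT}, settles $\xi$ and $\xi^*$.
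\end{proof}

\subsection{Degrees and constant terms}

\begin{lemma}\label{lem:degree}
We have $H^{d-1}(\rho\chi\xi^*)=0$ at every level. At a suitable level $K$, there is a class $\Eis\in H^{d-1}_{\{N\}}[\rho\chi\xi]$ with $\CT_{\xi\rho\chi}(\Eis)\neq0$.
\end{lemma}

\begin{proof}
At an infinite place, write the $N$ characters in the parameter of the datum as $(z/\bar z)^{b_i}(z\bar z)^{s_i}$. The length of the Kostant representative is the number of roots of the unipotent radical which are positive on the infinitesimal character. These roots take three kinds of value.
\begin{itemize}
\item The values $\pm(b_i-b_j)+(s_i-s_j)$ occur for $i<j$ in different blocks. Exactly one of each pair is positive; for the blocks $\rho$ and $\chi$ this is the condition $|a_{\tau,i}|\geq\frac32$. The lowest degree of cohomology of the Levi is the number of pairs $i<j$ in the same block. Together these contribute $N(N-1)/2$.
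\item The values $\pm(b_i-b_j)+(s_i+s_j)$ occur for all $i<j$. Both are positive for the $k/2$ pairs taken from $\rho$ and $\chi$, and otherwise exactly one is. These contribute $N(N-1)/2+k/2$.
\item The values $2s_i$ contribute $N-k$ for $\rho\chi\xi$, and $N$ for $\rho\chi\xi^*$.
\end{itemize}
So the lowest degree is $d-ek/2$ for $\rho\chi\xi$, and $d+ek/2$ for $\rho\chi\xi^*$. This gives the first claim. The cohomology of the Levi modulo its split centre is a shift of an exterior algebra on $eN-3$ generators of degree one. Hence the archimedean part of $H^{d-1}(\rho\chi\xi)$ is non-zero. The same count applies to $\xi\rho\chi$.

The operator interchanging $\rho$ and $\chi$ is the value at $s=\frac12$ of
\begin{equation}\label{eq:intertwine}
\frac{\Lambda(\Pi,s)}{\epsilon(\Pi,s)\Lambda(\Pi,s+1)}\bigotimes_vR_v(s).
\end{equation}
Here $\Lambda$ is the completed $L$-function, and the normalised operators $R_v(s)$ are holomorphic for $\mathrm{Re}(s)\geq0$ \cite[I.10]{MW}. So this operator is holomorphic. The operators moving $\xi$ to the left converge absolutely. Proposition \ref{prop:franke}(2) therefore applies with $J=\{N\}$.

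The convergent operator from $\rho\chi\xi$ to $\xi\rho\chi$ is a tensor product of non-zero local operators, and these are non-zero on the spherical vectors at unramified places. At infinity we have $|b_i-b_j|>|s_i-s_j|$ for all $i\neq j$. The principal series of $\GL_N(\C)$ is then irreducible, so the local operator is an isomorphism. The second claim follows.
\end{proof}

Fix $K$, $S$ and $\Eis$. Put $x=\CT_{\rho\chi\xi}(\Eis)$. Let $\Theta:\T^S\to\cO$ be the eigensystem of $\rho\chi\xi$, and let $\fm$ be the maximal ideal containing its kernel. Enlarging $E$, we may assume that the decompositions of Proposition \ref{prop:franke} at level $K$, and the class $\Eis$, are defined over $E$.

\subsection{A cocycle on the boundary}

The closed cover of $\partial Y$ by the $Y_j$ gives a Mayer--Vietoris spectral sequence
\begin{equation}\label{eq:MV}
E_1^{a,q}=\bigoplus_{|J|=a+1}H^q(Y_J,\cO)\ \Longrightarrow\ H^{a+q}(\partial Y,\cO).
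\end{equation}
Let $Z$ be the union of those $Y_J$ for which $M_J$ contains no conjugate of $M_{\{n,n+1,N\}}$. There is a relative version of \eqref{eq:MV}, with terms $H^q(Y_J,Y_J\cap Z;\cO)$, which maps to \eqref{eq:MV}. It vanishes for $a\geq3$, since $Y_J\subset Z$ when $|J|\geq4$.

\begin{proposition}\label{prop:cocycle}
Suppose that $L(\Pi,\frac12)=0$. After multiplying $\Eis$ by a power of $p$, there is a cocycle $z=(z_{ij})$ in the relative $E_1^{1,d-1}$ with the following properties.
\begin{enumerate}
\item Its only possibly non-zero components are $z_{n+1,N}$, $z_{n,N}$ and $z_{n,N-1}$.
\item Each is an eigenvector for the spherical Hecke algebra of its Levi subgroup away from $S$. The eigenvalues are those of $\rho\chi\xi$, $\rho\chi\xi$ and $\rho\xi\chi$ respectively.
\item The class $z_{n+1,N}$ restricts on $Y_{\{n,n+1,N\}}$ to an eigenvector lifting $x$. It restricts to zero on every other $Y_J\subset Y_{\{n+1,N\}}$ with $|J|=3$.
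\end{enumerate}
\end{proposition}

\begin{proof}
We first work in absolute cohomology over $E$. By Proposition \ref{prop:franke}(1), there are unique classes
\[
z_{n+1,N}\in H^{d-1}_{\{n+1,N\}}[\rho\chi\xi],\qquad z_{n,N}\in H^{d-1}_{\{n,N\}}[\rho\chi\xi]
\]
with $\CT_{\rho\chi\xi}$ equal to $x$. Put $x'=\CT_{\rho\xi\chi}(z_{n,N})$. There is likewise a unique $z_{n,N-1}\in H^{d-1}_{\{n,N-1\}}[\rho\xi\chi]$ with $\CT_{\rho\xi\chi}$ equal to $x'$. Each of the three association classes has two elements, so two constant terms remain to be computed.

The first is $\CT_{\chi\rho\xi}(z_{n+1,N})$. It is induced by \eqref{eq:intertwine} at $s=\frac12$, so it vanishes by hypothesis.

The second is $\CT_{\rho\xi\chi^*}(z_{n,N-1})$. By the K\"unneth formula, it is induced by the corresponding map $H(\chi)\to H(\chi^*)$ for $U(1,1)$. The source of this map lies in degrees $e,\dots,2e-1$ and the target in degrees $0,\dots,e-1$, so it vanishes.

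The only components of the differential of $z$ are now $x-x$ on $Y_{\{n,n+1,N\}}$ and $x'-x'$ on $Y_{\{n,N-1,N\}}$. Thus $z$ is a cocycle.

The six blocks $\rho,\dots,\rho^*$ are all non-unitary. By Lemma \ref{lem:nores} and \cite{JS}, every cuspidal datum with eigensystem $\Theta$ is therefore associate to $\rho\chi\xi$. Hence $\Theta$ does not occur in the rational cohomology of any $Y_J\subset Z$. By Mayer--Vietoris, it does not occur in that of any $Y_J\cap Z$. So relative and absolute cohomology have the same generalised $\Theta$-eigenspaces, and $z$ lifts uniquely with all its properties. Finally, multiply by a power of $p$ to clear denominators and to kill torsion.
\end{proof}

\section{Constructing the congruence}\label{sec:cong}

Throughout this section we assume that $L(\Pi,\frac12)=0$.

\subsection{Level raising primes}

Let $V_1,V_2,\dots$ be the irreducible constituents of $V$. The character $\det V_i$ is de Rham, so it comes from an algebraic Hecke character. Write the absolute value of this character as $|\cdot|^{s_i\dim V_i}$. Then $s_i\in\Q$, and $0<s_i<1$ by \eqref{eq:JS}. Put $D=2t+3+s_1$.

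\begin{lemma}\label{lem:g}
There are $h\in p\Z_p\setminus\{0\}$ and $g\in G_F$, fixing the Galois closure of $F'$, with $\varepsilon(g)=\exp(h)$ and with the following property. The eigenvalues of $\sigma(g)$ are the numbers $\exp(hs)$ for the exponents $s$ below, where $j\in\{\pm1,\dots,\pm k/2\}$:
\[
\begin{array}{c|c|c|c|c|c}
V&\mathbf 1&V_\xi&V_{\xi^*}&V_{\chi^*}&V_{\rho^*}\\ \hline
s_i&0&-2t-2+jD&2+jD&-2t&-2t-s_i
\end{array}
\]
The conjugate $cgc^{-1}$ has the same eigenvalues on $\sigma$.
\end{lemma}

\begin{proof}
The extension $F'/F$ is totally ramified at a place where $V$ is unramified, so the $V_i$ remain irreducible on $G_{F'}$. On this group $V_\xi$ and $V_{\xi^*}$ are sums of characters.

Let $\mathfrak p$ be a prime of $L$ above $p$, with idempotent $1_{\mathfrak p}\in L\otimes\Q_p$. For small $h$, consider the local unit
\[
\exp\Big(\frac{h}{2ek}\Big(1+\frac{kD}{2y}(1_{\mathfrak p}-1_{\bar{\mathfrak p}})\Big)\Big)\in(F'\otimes\Q_p)^\times.
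\]
An algebraic character with Hodge--Tate weights $w_\tau$ takes the value $\prod_\tau\tau(u)^{w_\tau}$ on a unit $u$ close to $1$. The term $1_{\mathfrak p}-1_{\bar{\mathfrak p}}$ does not contribute for characters coming from $F$. On the unit above, $\varepsilon$ and the determinants of the constituents of $\sigma|_{G_{F'}}$ therefore take the values prescribed by the table.

The Lie algebra of $(\sigma\oplus\varepsilon)(G_{F'})$ is a semisimple $G_{F'}$-module. So it contains an invariant element with the same traces on the constituents as the logarithm of a lift of this unit. By Schur's lemma, that element is scalar on each constituent. Exponentiating a small multiple gives $g$.

The last claim holds because $\sigma^c\cong\sigma^\vee\otimes V_{\chi^*}$, and the table is stable under $s\mapsto-2t-s$.
\end{proof}

By Chebotarev's theorem, we can choose a sequence of primes $\ell\notin S$, split completely in $F'$, and places $\lambda\mid\ell$ of $F$, such that $\Frob_\lambda\to g$ in $G_{F,S}$. Then $\ell\to\exp(-h)$ in $\Z_p$, and we may assume that $\ell^{1/2}\in\Z_p$.

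Let $Q_\pi$ be the monic polynomial whose roots are the Satake parameters of the block $\pi$ at $\lambda$, and let $Q$ be the product over all six blocks. The roots of $Q$ are the eigenvalues of $\sigma(\Frob_\lambda)$, multiplied by a common unit. Let $\beta\in\cO$ be the root of $Q_\xi$ corresponding to $j=1$ in the table. Its exponent is $1+s_1$. Define
\[
\Delta_\ell=Q_\rho^\sharp(\beta),\qquad c_\ell=\#\GL_{2N}(\F_\ell)\cdot\frac{Q}{Q_\xi}(\beta)\cdot\Big(\frac{Q_\xi}{X-\beta}\Big)^\sharp(\beta).
\]
Comparing complex absolute values shows that $\Delta_\ell\neq0$. The exponent $s_1$ occurs in $V$ but not in $V_\xi$. The exponent $1+s_1$ occurs only once, and $\exp(h)$ is not a root of unity. Hence, after discarding finitely many $\ell$,
\begin{equation}\label{eq:limits}
v_p(\Delta_\ell)\to\infty,\qquad v_p(c_\ell)\text{ is bounded.}
\end{equation}

\subsection{Dividing the cocycle}

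Let $K(\lambda)\subset K$ be the subgroup of elements which are trivial modulo $\lambda$ in the component $\GL_{2N}(F_\lambda)$.

Take the direct limit of $H^q(Y_J,Y_J\cap Z;\cO)$, or of $H^q(Y_J,\cO)$, over all levels at $\lambda$. The result is a smooth representation of $\GL_{2N}(F_\lambda)$ induced from $P_J$. The unipotent radical acts trivially on the inducing module, because covers of $\ell$-power degree do not change the $p$-adic cohomology of the nilmanifold fibres. Since $\ell\neq p$, the $K(\lambda)$-invariants of the limit are the cohomology at level $K(\lambda)$.

For $a\in J$, the operation $f\mapsto f^{[a]}$ sets a class equal to zero on certain components of $Y_J$. It therefore commutes with restriction to deeper strata and with $\T^{S\cup\ell}$. Put
\[
Q_\beta=\frac{Q}{X-\beta},\qquad B=\frac{Q_\beta}{Q_\rho},
\]
and define relative integral classes of level $K(\lambda)$ by
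\[
z'_{n,N}=B(U)z_{n,N}^{[n]},\qquad z'_{n,N-1}=B(U)z_{n,N-1}^{[n]},\qquad z'_{n+1,N}=\frac{BQ_\chi^\sharp}{Q_\chi}(U)\,z_{n+1,N}^{[n+1]}.
\]
The other $z'_{ij}$ are zero.

\begin{lemma}\label{lem:divide}
The cochain $z'$ is a cocycle on which $\T^{S\cup\ell}$ acts by $\Theta$, and $Q_\beta(U)z=\Delta_\ell z'$.
\end{lemma}

\begin{proof}
Let $|J|=3$. If $n\in J$, then $z'_{ij}|_{Y_J}=B(U)(z_{ij}|_{Y_J})^{[n]}$ for all $i<j$ in $J$. For $z'_{n+1,N}$ this is Lemma \ref{lem:local} with $(a,b)=(n,n+1)$, and otherwise it is the definition. If $n\notin J$, all these restrictions vanish by Proposition \ref{prop:cocycle}. So $z'$ is a cocycle.

Lemma \ref{lem:local} with $b=2N$ shows that $Uz'=\beta z'$. The same lemma with $a=0$, and $b=n$ or $n+1$, gives $Q_\beta(U)z=Q_\rho^\sharp(U)z'$. The right-hand side equals $\Delta_\ell z'$.
\end{proof}

\subsection{Congruences with cusp forms}

Let $\T_\ell$ be the image of $\T^{S\cup\ell}$ in the endomorphisms of $H^d_{\mathrm{cusp}}(Y,E)_\fm$ at level $K(\lambda)$.

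\begin{theorem}\label{thm:cong}
There are integers $M_\ell\to\infty$ such that $\Theta$ induces a homomorphism $\T_\ell\to\cO/\varpi^{M_\ell}$.
\end{theorem}

\begin{proof}
We work at level $K(\lambda)$. The relative spectral sequence has only the columns $a=0,1,2$, so $z'$ survives in it. Passing to \eqref{eq:MV} and taking the $\fm$-part, we obtain a class $\zeta\in H^d(\partial Y,\cO)_\fm$. It vanishes on each $Y_j$, and its image in $E_\infty^{1,d-1}\subset E_2^{1,d-1}$ is the class of $z'$.

By Theorem \ref{thm:CS}, $\zeta$ lifts to the torsion-free module $H^d(Y,\cO)_\fm$. The lift vanishes on each $Y_j$, so it is cuspidal by Proposition \ref{prop:franke}.

Let $T\in\T^{S\cup\ell}$ map to zero in $\T_\ell$. Then $T\zeta=0$, so $\Theta(T)z'$ is a coboundary in \eqref{eq:MV}. In particular, there are classes $f_j\in H^{d-1}(Y_j,\cO)$ with
\[
\Theta(T)z'_{n+1,N}=f_N-f_{n+1}\quad\text{on }Y_{\{n+1,N\}}.
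\]
Invert $p$ and take the $\rho\chi\xi$-component on $Y_{\{n,n+1,N\}}$. The class $f_{n+1}$ contributes nothing, because
\[
H^{d-1}_{\{n+1\}}[\rho\chi\xi]\cong H^{d-1}(\rho\chi\xi^*)=0.
\]
By Lemma \ref{lem:divide}, we obtain $\CT_{\rho\chi\xi}(f_N)=\Theta(T)\Delta_\ell^{-1}Q_\beta(U)x$. By Proposition \ref{prop:franke}(1), the component of $f_N$ in $H_{\{N\}}[\rho\chi\xi]$ is then $\Theta(T)\Delta_\ell^{-1}Q_\beta(U)\Eis$. Writing $x''=\CT_{\xi\rho\chi}(\Eis)\neq0$, we get
\begin{equation}\label{eq:other}
\CT_{\xi\rho\chi}(f_N)=\Theta(T)\Delta_\ell^{-1}Q_\beta(U)x''.
\end{equation}

Let $I=\{k,k+n,N\}$. Regard both sides of \eqref{eq:other} as functions on $\GL_{2N}(F_\lambda)$, and sum their values over $M_I(\F_\ell)$. On integral classes this sum is a corestriction to level $K$. So the left-hand side lands in a finitely generated $\cO$-module $\mathcal L$ which is independent of $\ell$, namely the projection to $H(\xi\rho\chi)$ of $H^{d-1}(Y_I,\cO)$ at level $K$.

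On the right-hand side we may compute in a principal series. Order its parameters so that the roots of $Q_\xi$ come first, with $\alpha_k=\beta$. Apply Lemma \ref{lem:local} with $(a,b)=(0,k-1)$ and $(k-1,k)$. On $P_{(k,2N-k)}(F_\lambda)K_0$ it gives
\[
Q_\beta(U)x''=\frac{Q}{Q_\xi}(\beta)\cdot\Big(\frac{Q_\xi}{X-\beta}\Big)^\sharp(\beta)\cdot(x'')^{[k-1]}.
\]
The sum of $(x'')^{[k-1]}$ over $M_I(\F_\ell)$ is $x''$ times $\ell^{k-1}\#M_I(\F_\ell)/\#\mathbb P^{k-1}(\F_\ell)$. This integer divides $\#\GL_{2N}(\F_\ell)$ in $\Z_p$. Hence
\[
\Theta(T)\Delta_\ell^{-1}c_\ell\,x''\in\mathcal L.
\]
It follows that $v_p(\Theta(T))\geq v_p(\Delta_\ell)-v_p(c_\ell)-C$, where $C$ depends only on $x''$ and $\mathcal L$. We conclude by \eqref{eq:limits}.
\end{proof}

\section{The Selmer class}\label{sec:class}

\subsection{Modules over the Hecke algebra}

We keep the assumptions of Section \ref{sec:cong}, and discard those $\ell$ with $M_\ell<1$. The ring $\T_\ell$ is local, reduced, and finite flat over $\cO$. For each cuspidal $\pi$ contributing to it, put $R_\pi=r(\BC(\pi)\otimes\chi^{-1})$. This representation is unramified outside $S$, $\lambda$ and $\lambda^c$. It is crystalline, with Hodge--Tate weights independent of $\pi$ and $\ell$.

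Let $\mathcal R\subset\prod_\pi\mathrm{End}(R_\pi)$ be the $\T_\ell$-algebra generated by $G_F$. It is finite over $\cO$. By Chebotarev's theorem, the trace takes values in $\T_\ell$, and $\Theta$ carries it to $\mathrm{tr}\,\sigma$ modulo $\varpi^{M_\ell}$. As $p>2N$, the same is true of the characteristic polynomials of all elements of $\cO[G_F]$.

Let $\gamma$ be a Frobenius element at a place above $r$. By Lemma \ref{lem:data}(1) and Hensel's lemma, its eigenvalue congruent to $1$ defines an idempotent $\be\in\T_\ell[\gamma]$, of rank one in every $R_\pi$. Set
\[
W_\ell=\mathcal R\be\otimes_{\T_\ell}\cO/\varpi^{M_\ell},\qquad C_\ell=(1-\be)\mathcal R\be\otimes_{\T_\ell}\cO/\varpi^{M_\ell}.
\]
We have $\be\mathcal R\be=\T_\ell\be$, and $\Theta(\mathrm{tr}(g'\be))=1$ for all $g'\in G_F$. The trace therefore gives an exact sequence of $G_F$-modules
\[
0\to C_\ell\to W_\ell\to\cO/\varpi^{M_\ell}\to0,
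\]
and $\be$ generates $W_\ell$ over $\cO[G_F]$.

\begin{lemma}\label{lem:module}
The length of $C_\ell$ is at least $M_\ell$, and the number of generators of $W_\ell$ over $\cO$ is bounded independently of $\ell$.
\end{lemma}

\begin{proof}
Suppose that $(1-\be)\mathcal R\be$ is not a faithful $\T_\ell$-module. Then, for some $\pi$, the line $\be R_\pi$ is stable under $G_F$. Let $\kappa$ be the character by which $G_F$ acts on it. Its reduction is a constituent of $\bar\sigma$ on which $\gamma$ acts trivially, so $\bar\kappa=1$. On the other hand $\kappa$ is crystalline, so it is algebraic, and \eqref{eq:JS} forces its weight to be $2t$. Thus $\kappa\kappa^c\varepsilon^{2t}$ is unramified at $p$, and so is $\bar\varepsilon^{2t}$. This is impossible, because $2t$ is odd and $p$ is odd and unramified in $F$.

So the module is faithful, and its Fitting ideal is zero. The Fitting ideal of $C_\ell$ over $\cO/\varpi^{M_\ell}$ is then zero too, which proves the first claim.

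By Cayley--Hamilton, any element of $\cO[G_F]$ which kills $\bar\sigma^{\mathrm{ss}}$ has $2N$th power zero on $W_\ell/\varpi$. Since $p>2N$, the Nagata--Higman theorem shows that the ideal of such elements acts nilpotently, with bounded index. Hence $\ker\bar\sigma^{\mathrm{ss}}$ acts on $W_\ell/\varpi$ through a $p$-group of bounded exponent and class. This group is ramified at boundedly many places of a fixed number field. By class field theory it has boundedly many generators, so it has bounded order. As $W_\ell$ is a cyclic module, the second claim follows.
\end{proof}

\subsection{Passing to the limit}

\begin{theorem}\label{thm:main}
Let $F$ be a CM field containing an imaginary quadratic field, let $\Pi$ satisfy $(*)$, and let $p$ be good for $\Pi$. If $L(\Pi,\frac12)=0$, then $\Sel(F,V)\neq0$.
\end{theorem}

\begin{proof}
Fix a non-principal ultrafilter on our sequence of primes; ``almost all $\ell$'' refers to it. Let $W_\infty$ be the inverse limit over $j$ of the ultraproducts of the $W_\ell/\varpi^j$, and define $C_\infty$ similarly. By Lemma \ref{lem:module}, the module $W_\infty=\cO\be\oplus C_\infty$ is finitely generated over $\cO$, and $C_\infty[1/p]\neq0$. The abstract group $\Gamma=\prod_\ell G_F$ acts on $W_\infty$, with $\be$ as a generator. It also acts on $\sigma$, by taking limits of matrices.

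Choose an irreducible quotient $A$ of $C_\infty[1/p]$. Let
\[
0\to A\to W\to E\to0
\]
be the corresponding quotient of $W_\infty[1/p]$. By Cayley--Hamilton, the kernel of $E[\Gamma]\to\mathrm{End}(\sigma)$ acts on $A$ by nilpotent elements, and hence by zero. So $A$ is a constituent of $\sigma$. The element $\gamma$ fixes $\be$ and does not have the eigenvalue $1$ on $A$. Hence $A\neq\mathbf 1$, and any splitting of the extension would have image $E\be$. As $\be$ generates $W$, the extension is non-split.

Let $A_0\subset W_0$ be the images of $C_\infty\subset W_\infty$. The extension is already non-split on a finitely generated subgroup of $\Gamma$. So there is an $a$ such that, for all $j>a$, its class modulo $\varpi^j$ is not killed by $\varpi^{j-a}$. For each $j$ and almost all $\ell$, the finite module $W_0/\varpi^j$ is a quotient of $W_\ell$. This gives classes
\[
u_{\ell,j}\in H^1(F,A_0/\varpi^j),\qquad \varpi^{j-a}u_{\ell,j}\neq0,
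\]
which are unramified outside $S$, $\lambda$ and $\lambda^c$.

The restriction of $u_{\ell,j}$ to inertia at $\lambda$ or $\lambda^c$ lies in the Frobenius invariants of $A_0(-1)/\varpi^j$. The exponent $1$ does not appear in Lemma \ref{lem:g}. These invariants are therefore killed by some $\varpi^b$, with $b$ independent of $j$ and of large $\ell$. So $\varpi^bu_{\ell,j}$ lies in the finite group $H^1(G_{F,S},A_0/\varpi^j)$. Taking the ultralimit in $\ell$, and then the inverse limit in $j$, gives a non-torsion class $u\in H^1(G_{F,S},A_0)$.

Modulo each $\varpi^j$, the extension defined by $u$ is a subquotient of a sum of copies of some $W_\ell$. It is therefore a subquotient of a lattice in a crystalline representation whose Hodge--Tate weights lie in a fixed interval. By Liu's proof of Fontaine's conjecture \cite{Liu}, a $p$-adic representation with this property is crystalline. Thus $\Sel(F,A)\neq0$. By Lemma \ref{lem:data}(2), $A$ must be a constituent of the semisimple representation $V$.
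\end{proof}

\section{Non-vanishing of twists}\label{sec:nonvan}

\subsection{Simultaneous non-vanishing}

We prove Theorem B for several representations at once.

\begin{theorem}\label{thm:nonvan}
Let $F$ be totally real or CM, and let $\Pi_1,\dots,\Pi_h$ satisfy $(*)$. Suppose that for infinitely many $p$ their Galois representations $V^{(1)},\dots,V^{(h)}$ are all irreducible. Then there are infinitely many finite order characters $\eta$ with $L(\Pi_i\times\eta,\frac12)\neq0$ for all $i$.
\end{theorem}

\begin{proof}
By the proof of Lemma \ref{lem:good}, we can choose such a $p$ which is good for every $\Pi_i$, with a common auxiliary prime $r$. Choose an imaginary quadratic field $F_0$ in which $p$ and $r$ split, and which is ramified at some prime where $F$ and the $\Pi_i$ are not. Let $\tilde F=FF_0$, and let $\omega$ be the quadratic character of $\tilde F/F$. The base changes $\tilde\Pi_i$ to $\tilde F$ are cuspidal \cite{AC} and satisfy $(*)$.

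Exactly half of the Hodge--Tate weights of $V^{(i)}$ are positive. If $F$ is totally real, then $(*)$ forces $V^{(i)}$ to have even dimension, and each complex conjugation has trace zero on it \cite[Theorem 1.1]{CLH}. In both cases, every finite order twist of $V^{(i)}$ has $\delta=0$.

Let $\Sigma_0$ be the set of finite places where some $\Pi_i$ ramifies. Choose a finite order character $\eta_0$, trivial above $pr$, such that at each $v\in\Sigma_0$ a Frobenius lift does not have the eigenvalue $q_v^{-1}$ on any of the representations
\[
V^{(i)}\otimes\eta_0,\qquad V^{(i)}\otimes\eta_0\omega.
\]
Apply Proposition \ref{prop:twist} to these representations, with $\Sigma$ containing $\Sigma_0$ and the places above $pr$. Let $\eta$ be the product of $\eta_0$ and the resulting character. At the finite places outside $\Sigma_0$ and prime to $p$, the eigenvalue $q_v^{-1}$ is excluded by \eqref{eq:JS}. Hence
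\[
\Sel(\tilde F,V^{(i)}\otimes\eta)=H^1_f(F,V^{(i)}\otimes\eta)\oplus H^1_f(F,V^{(i)}\otimes\eta\omega)=0.
\]
The prime $p$ is good for $\tilde\Pi_i\times\eta$. Theorem \ref{thm:main} therefore gives
\[
L(\Pi_i\times\eta,\tfrac12)\,L(\Pi_i\times\eta\omega,\tfrac12)=L(\tilde\Pi_i\times\eta,\tfrac12)\neq0.
\]
Enlarging $\Sigma$ produces infinitely many such $\eta$.
\end{proof}

If $\Pi_v$ is supercuspidal, then $V$ is irreducible whenever $v\nmid p$, by local-global compatibility at $v$. So Theorem B follows from Theorem \ref{thm:nonvan}. Theorem A follows from Theorem \ref{thm:main} and Lemma \ref{lem:good}.

\end{document}
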